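\documentclass[12pt]{amsart}

\newtheorem{theo}{{\bfseries Theorem}}[section]
\newtheorem{prop}[theo]{{\bfseries Proposition}}
\newtheorem{lem}[theo]{{\bfseries Lemma}}
\newtheorem{df}[theo]{{\bfseries Definition}}
\newtheorem{prob}[theo]{Problem}

\usepackage{amssymb,amsmath,latexsym}
\numberwithin{equation}{section}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Act}{\mathcal{A}}
\newcommand{\Proc}{\mathcal{P}}
\newcommand{\dbar}{\bar d}
\newcommand{\pf}{\noindent{\bfseries Proof:} }
\newcommand{\QED}{\par QED \vspace{.5cm}}

\begin{document}
\title[A generic action without property (T)]
{A generic measure preserving action without property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Rohlin property, measure preserving action, conjugacy class,
property (T), wreath-like product}
\thanks{{\it 2020 Mathematics Subject Classification.}
Primary 37A15, 22F10, Secondary 22D55, 20F67, 03E15}

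\begin{abstract}
We construct a countable group $\Gamma$ without Kazhdan's property (T)
whose space of probability measure preserving actions contains a dense
$G_\delta$ conjugacy class. The generic action is free and weakly mixing,
and $\Gamma$ can be made to contain any given countable group. We also
give a finitely presented group with property (T) for which every
conjugacy class of actions is meager.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\Aut(\mu)$ be the Polish group of automorphisms of a standard
atomless probability space $(X_0,\mu)$. The actions of a countable group
$\Gamma$ on $X_0$ form a Polish space
$\Act(\Gamma)=\mathrm{Hom}(\Gamma,\Aut(\mu))$, on which $\Aut(\mu)$ acts by
conjugation. We say that $\Gamma$ has a \emph{generic action} when one
conjugacy class is a dense $G_\delta$ subset of $\Act(\Gamma)$. A dense
class always exists, by a theorem of Glasner, Thouvenot and Weiss
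\cite{GTW} and of Hjorth. So the only alternative is that all classes are
meager.

On the Cantor set generic actions occur for familiar groups. Kechris and
Rosendal \cite{KR} found one for $\mathbb Z$, and Akin, Glasner and Weiss
\cite{AGW} described it. Free groups have one \cite{Kw}, while
$\mathbb Z^2$ does not \cite{H}. Doucha \cite{D} characterized the groups
concerned in terms of projectively isolated subshifts; see also \cite{DMT}.

In ergodic theory the classical results go the other way. All classes are
meager for $\mathbb Z$, see \cite{dJ}. Foreman and Weiss \cite{FW} proved
this for every infinite amenable group, and showed that conjugation is
then turbulent. It has been asked whether all classes are meager for every
infinite group, and how far turbulence extends among the groups without
property (T); see \cite[Section 13]{K} and \cite{M}. Property (T) is the
natural candidate for a dividing line. It is exactly what prevents the
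weakly mixing actions from being residual \cite{KP}, and it is the source
of the conditional genericity results of \cite{DMV}.

Here we show that property (T) is neither necessary nor sufficient. The
main result, Theorem \ref{main}, is that \emph{every countable group embeds
in a countable group which does not have property (T) and which has a
generic action}. For such a group a residual set of actions consists of
copies of one weakly mixing system, so the Foreman--Weiss theorem does not
extend to all groups without property (T). The groups we construct are not
finitely generated. In the last section we give a finitely presented group
with property (T) and no generic action.

The proof looks for processes which are determined, up to a small error in
the $\dbar$ metric, by finitely many statistics of an extension. They are
measure theoretic analogues of Doucha's subshifts. Our group is an
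increasing union of subgroups, and two separate mechanisms are at work. The
first determines the process along one of these subgroups. The second
forces its translates along the other cosets to be independent, although
the given statistics say nothing about those cosets. Forced independence of
this kind was used by Salo \cite{Sa} in symbolic dynamics. We obtain it
from the wreath-like products of Chifan, Ioana, Osin and Sun \cite{CIOS}.

\section{Group Constructions}

All groups in this section are countable. A \emph{Kazhdan group} is a
group with property (T). Such groups are finitely generated, and the class
is closed under quotients and finite products. If $\xi_k$ are vectors in
unitary representations of a Kazhdan group and $\|g\xi_k-\xi_k\|\to0$ for
each $g$, then the distance from $\xi_k$ to the invariant vectors tends to
zero. For these facts see \cite{BHV}.

Call a group \emph{admissible} if it is Kazhdan, torsion-free and
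non-elementary hyperbolic. Torsion-free cocompact lattices in $Sp(2,1)$ are
examples. We use two results on hyperbolic groups. The first is due to
Olshanskii \cite[Theorem 2]{Ol}. The second combines the existence of
hyperbolically embedded free subgroups \cite[Theorem 2.24]{DGO} with Sun's
Cohen--Lyndon theorem \cite[Theorem 2.5]{Su}.

\begin{theo}\label{quoted}
Let $D$ be a torsion-free, non-elementary hyperbolic group.
\begin{enumerate}
\item[(a)] Each non-elementary subgroup of $D$ maps onto some torsion-free,
non-elementary hyperbolic quotient of $D$.
\item[(b)] There are a free subgroup $F\subset D$ of rank $3$ and a finite
set $\Phi\subset F\setminus\{1\}$ with the following property. If
$N_0\lhd F$ is disjoint from $\Phi$ and $N$ is its normal closure in $D$,
then $N$ is the free product of the groups $tN_0t^{-1}$, where $t$ runs
over some left transversal of $FN$ in $D$.
\end{enumerate}
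\end{theo}

\begin{lem}\label{split}
An admissible group $D$ has admissible quotients $Q_0,Q_1,\dots$ such that
the diagonal map $D\to Q_0\times\dots\times Q_k$ is onto for every $k$.
\end{lem}

\pf Apply Theorem \ref{quoted}(a) to a proper non-elementary subgroup. This
gives an admissible quotient $Q_0=D/M$ with $M\ne1$. A nontrivial normal
subgroup of $D$ is non-elementary, so $M$ maps onto an admissible quotient
$D'$ of $D$. Then $D\to Q_0\times D'$ is onto. Repeat with $D'$ in place of
$D$.
\QED

For finitely generated $A$ the next result is in \cite{CIOS}. We need it
for all countable $A$, and we follow the same method.

\begin{prop}\label{wreath}
Let $D$ be admissible and let $A$ be a countable group. Then $D$ has a
quotient $W$ which fits into an exact sequence
\[
1\longrightarrow\bigoplus_{b\in B}A_b\longrightarrow W\longrightarrow
B\longrightarrow1,
\]
where $A_b\cong A$ and $wA_bw^{-1}=A_{\bar wb}$, with $\bar w$ the image of
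$w$ in $B$. In particular, $A$ embeds in a Kazhdan group.
\end{prop}

\pf Let $a_1,a_2,\dots$ list the elements of $A$. Take $F$ and $\Phi$ from
Theorem \ref{quoted}(b) and let $x,y,u$ be a basis of $F$. By residual
finiteness, $\langle x,y\rangle$ has a subgroup $V$ with an infinite basis
$v_1,v_2,\dots$ which contains no nonempty subword of a reduced word from
$\Phi$. Put $r_k=uv_ku^{-1}v_k^{-1}$ and let $N_0$ be the normal closure of
the $r_k$ in $F$. Then $Q=F/N_0$ is an HNN extension of
$\langle x,y\rangle$, and $N_0\cap\Phi=\emptyset$ by Britton's lemma.

Define $c:Q\to A$ as follows. If $q\in V$ and the reduced word for $q$ in
the letters $v_j^{\pm1}$ begins with $v_k$, let $c(q)=a_k^{-1}$. In all
other cases let $c(q)=1$. Then
\[
c(1)c(v_k)^{-1}=a_k,\qquad c(q)c(qv_k)^{-1}=1\quad\text{for }q\ne1 .
\]
In the Cayley graph of $Q$, label the $u$-edge starting at $q$ by $c(q)$,
and label the $x$- and $y$-edges by $1$. Multiplying the labels along loops
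at $1$ defines a homomorphism $\varphi_0:N_0\to A$. The loop which reads
$r_k$ starting from $q$ has product $c(q)c(qv_k)^{-1}$. Hence
$\varphi_0(r_k)=a_k$, and $\varphi_0(fr_kf^{-1})=1$ for
$f\in F\setminus N_0$.

Let $N$ be the normal closure of $N_0$ in $D$. After conjugating the free
product decomposition of Theorem \ref{quoted}(b) by an element of $N$, we
can assume that the factor belonging to the coset $FN$ is $N_0$ itself.
Extend $\varphi_0$ to $\varphi:N\to A$ by killing the other factors. If
$g\notin FN$ then $gN_0g^{-1}$ is conjugate in $N$ to one of those factors.
If $g\in FN\setminus N$ then $g=nf$ with $n\in N$ and $f\in F\setminus N_0$.
It follows that
\begin{equation}\label{phi}
\varphi(r_k)=a_k,\qquad \varphi(gr_kg^{-1})=1\quad\text{for }
g\in D\setminus N .
\end{equation}

Put $B=D/N$, choose representatives $g_b$ with $g_1=1$, and define
$\Psi:N\to A^B$ by $\Psi(n)(b)=\varphi(g_b^{-1}ng_b)$. The kernel of $\Psi$
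is the intersection of all the conjugates of $\ker\varphi$, so it is normal
in $D$. Let $W=D/\ker\Psi$ and $R=\langle r_1,r_2,\dots\rangle$. By
\eqref{phi}, $\Psi$ maps $g_bRg_b^{-1}$ onto the $b$-th coordinate subgroup
$A_b$. Since $A_b$ is normal in $A^B$, the same is true of $gRg^{-1}$ for
every $g\in Ng_b$. These subgroups generate $N$. Thus
$\Psi(N)=\bigoplus_bA_b$, and $W$ permutes the summands as stated.
\QED

The following is the basic step of our construction.

\begin{prop}\label{step}
Let $D$ be admissible and let $G$ be a countable group. There are a
quotient $W$ of $D$ and a countable group $G'$, containing $G\times W$ with
infinite index, such that
\[
gGg^{-1}\subset W\qquad\text{for every }g\in G'\setminus(G\times W).
\]
\end{prop}

\pf Apply Proposition \ref{wreath} to $A=\bigoplus_{k\in\mathbb N}G^{(k)}$,
a direct sum of copies of $G$, and identify $A$ with $A_1$. For $b\in B$ put
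$G_{(b,k)}=wG^{(k)}w^{-1}$, where $\bar w=b$. This does not depend on $w$,
because $G^{(k)}$ is normal in $\bigoplus_bA_b$. The group $W$ permutes the
$G_{(b,k)}$ through the free action of $B$ on $B\times\mathbb N$.

Let $J$ be the coset space $(B*\langle s\rangle)/B$, with $s$ of infinite
order, and let $j_0$ be its base point. The group $B$ acts freely on
$J\setminus\{j_0\}$ with infinitely many orbits. So we can identify this
$B$-set with $B\times\mathbb N$. Put $G_{j_0}=G$. Then
$\Sigma=\bigoplus_{j\in J}G_j$ is a normal subgroup of $G\times W$ with
quotient $B$. Choose an automorphism $\sigma$ of $\Sigma$ with
$\sigma(G_j)=G_{sj}$ for all $j$, and form the HNN extension
\[
G'=\langle\, G\times W,\ s\ :\ sxs^{-1}=\sigma(x)\text{ for }x\in\Sigma\,\rangle .
\]
Here $\Sigma$ is normal, $G'/\Sigma=B*\langle s\rangle$, and $G\times W$ is
the preimage of $B$. So $G'$ acts transitively on $J$, the stabilizer of
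$j_0$ is $G\times W$, and $gG_jg^{-1}=G_{gj}$. Finally, $G_j\subset W$ for
$j\ne j_0$.
\QED

\section{The Pinning Lemma}

A \emph{$\Gamma$-system} is a measure preserving action of $\Gamma$ on a
standard probability space, atoms being allowed. For a function $f$ we
write $\gamma f=f\circ\gamma^{-1}$. A \emph{partition} is a measurable map
$P$ to a finite set $I$. Its \emph{$\Gamma$-process} is the distribution of
$(\gamma P)_{\gamma\in\Gamma}$, a shift invariant measure on $I^\Gamma$.
These measures form a set $\Proc(\Gamma,I)$ which is compact and metrizable
in the weak topology.

The distance $\dbar(\nu,\nu')$ is the infimum of $\Pr(y(1)\ne y'(1))$ over
all joinings of $\nu$ and $\nu'$. It does not increase when the processes
are restricted to a subgroup. The processes of two partitions $P,P'$ of one
system are at distance at most $\Pr(P\ne P')$. Also, $\dbar$ is bounded by
the total variation distance: join the common part $\nu\wedge\nu'$
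diagonally and the remainders independently.

We begin with the standard relative form of co-induction.

\begin{lem}\label{ext}
Let $E$ be a subgroup of $\Gamma$, let $X$ be a $\Gamma$-system, and let
$p:X\to Z$ and $q:Y\to Z$ be factor maps of $E$-systems. There are a
$\Gamma$-system $\tilde X$, a $\Gamma$-factor map $\pi:\tilde X\to X$ and an
$E$-factor map $r:\tilde X\to Y$ with $qr=p\pi$.
\end{lem}

\pf Let $(m_z)$ be the disintegration of the measure of $Y$ over $Z$. The
points of $\tilde X$ are the pairs $(x,y)$, where $x\in X$ and
$y:\Gamma\to Y$ satisfies $y(\gamma e)=e^{-1}y(\gamma)$ for $e\in E$. Given
$x$, let the $y(\gamma)$, for $\gamma$ in a left transversal of $E$, be
independent with distributions $m_{p(\gamma^{-1}x)}$. As $em_z=m_{ez}$, the
resulting measure does not depend on the transversal. It is therefore
preserved by $\delta(x,y)=(\delta x,y(\delta^{-1}\,\cdot))$. Put
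$\pi(x,y)=x$ and $r(x,y)=y(1)$.
\QED

When $X$ and $Z$ are points, $\tilde X$ is the system \emph{co-induced} from
$Y$. It is a product of copies of $Y$ indexed by $\Gamma/E$. If the index is
infinite then it is ergodic, since any finite set of cosets can be
translated off itself.

\begin{lem}\label{amalg}
Let $E=H*_SE_0$. Let $Y_0$ be an $H$-system, $Y_1$ an $E_0$-system and
$q_0:Y_1\to Y_0$ an $S$-factor map. There are an $E$-system $Y$ and an
$E_0$-factor map $r:Y\to Y_1$ such that $q_0r$ is $H$-equivariant.
\end{lem}

\pf We build $S$-factor maps $q_j:Y_{j+1}\to Y_j$, where $Y_j$ is an
$H$-system for even $j$ and an $E_0$-system for odd $j$. Given $q_j$, apply
Lemma \ref{ext} to the group acting on $Y_j$ and its subgroup $S$, with
$X=Z=Y_j$ and $Y=Y_{j+1}$. This gives $Y_{j+2}$ and $q_{j+1}$, with
$q_jq_{j+1}$ equivariant for that group. The inverse limit carries an action
of $H$ and an action of $E_0$, and they agree on $S$.
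\QED

The next lemma rests on the uniqueness of invariant means, due to
Rosenblatt \cite{R} and Schmidt \cite{Sc}.

\begin{lem}\label{model}
Let $\Lambda$ be Kazhdan and let $\nu\in\Proc(\Lambda,I)$ be ergodic. Then
$(I^\Lambda,\nu)$ is isomorphic to a uniquely ergodic action of $\Lambda$ on
a compact, metrizable, zero-dimensional space $Z$, in such a way that the
coordinate at $1$ becomes a continuous map $P:Z\to I$.
\end{lem}

\pf By Day's convexity argument, an invariant mean on $L^\infty(\nu)$ is a
limit of a net of probability densities $f_i$ with
$\|\lambda f_i-f_i\|_1\to0$ for all $\lambda$. The unit vectors $\sqrt{f_i}$
are almost invariant. By property (T) and ergodicity they converge to $1$.
So $\nu$ is the only invariant, finitely additive probability on the measure
algebra $\mathfrak M$.

Fix $b\in\mathfrak M$ and $j\ge1$. There is a finite set
$\mathfrak F(b,j)\ni b$ such that every invariant, finitely additive
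probability on an invariant subalgebra containing $\mathfrak F(b,j)$ gives
$b$ a mass within $1/j$ of $\nu(b)$. Otherwise an ultralimit of
counterexamples, taken over the finite subsets of $\mathfrak M$, would
contradict the first paragraph. Choose a countable invariant subalgebra
which contains the cylinder sets and which contains every
$\mathfrak F(b,j)$ whenever it contains $b$. Let $Z$ be its Stone space.
\QED

We can now control an arbitrary ergodic process of a Kazhdan group, provided
that a suitable auxiliary group commutes with it.

\begin{lem}\label{pin} {\bfseries [The Pinning Lemma]}
Let $\Lambda$ be Kazhdan and let $\nu\in\Proc(\Lambda,I)$ be ergodic. There
is a countable group $E=E(\Lambda,\nu)$ with the following property.

Suppose that a countable group $\Gamma$ contains $\Lambda\times K$, where $K$
is Kazhdan and contains a copy of $E$. Let $P$ be a $K$-invariant partition
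of a $\Gamma$-system $X$ whose $\Lambda$-process is $\nu$. Then there are an
extension $\tilde X$ of $X$ and a finite valued function $v$ on $\tilde X$
such that, whenever the $\Gamma$-processes of partitions $(P_k,v_k)$ of
systems $X_k$ converge weakly to that of $(P,v)$, the $\Lambda$-processes of
$P_k$ converge to $\nu$ in $\dbar$.
\end{lem}

\pf \emph{The group.} Take $Z$ from Lemma \ref{model}. Let $\mathcal B$ be
its algebra of clopen sets and let $b_i=\{P=i\}\in\mathcal B$. Let
$\mathbb D$ be the symmetry group of the regular octagon $\Omega$ of eighth
roots of unity. Write $\alpha$ for complex conjugation and $\theta$ for the
rotation by $\pi/4$, and put $\beta=\theta\alpha\theta^{-1}$ and
$z=\theta^4$. Then $z$ is central and $\alpha\beta=z\beta\alpha$.

Let $C$ be the countable group of continuous maps $Z\to\mathbb D$. It
contains $\mathbb D$ as the constant maps. For $g\in\mathbb D$ and
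$b\in\mathcal B$ let $g^b\in C$ be equal to $g$ on $b$ and to $1$ elsewhere.
The elements $z^b$ are central in $C$, and
\begin{equation}\label{comm}
\alpha^a\beta^b=\beta^b\alpha^az^{a\cap b}\qquad(a,b\in\mathcal B).
\end{equation}
Put $E_0=C\rtimes\Lambda$ and
$S=\{\alpha^b:b\in\mathcal B\}\rtimes\Lambda$, and let $\rho:E_0\to\Lambda$
be the quotient map. By Proposition \ref{wreath}, $S$ lies in a Kazhdan group
$H_0$. Embed $S$ in the Kazhdan group $H=\Lambda\times H_0$ by
$s\mapsto(\rho(s),s)$ and define
\[
E=H*_SE_0 .
\]
The first coordinate of $H$ extends $\rho$ to a homomorphism
$\rho:E\to\Lambda$.

\emph{The extension.} The group $E_0$ acts on $Z\times\Omega$, with uniform
measure on $\Omega$, by $c(x,\omega)=(x,c(x)\omega)$ and
$\lambda(x,\omega)=(\lambda x,\omega)$. Let
$v(x,\omega)=\sqrt2\,\mathrm{Re}\,\omega$. This function is $S$-invariant.
Let $H$ act on the pairs $(x,v)$ through $\rho$ in the first coordinate and
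trivially in the second. Lemma \ref{amalg} gives an $E$-system $Y$, with
$Z\times\Omega$ as an $E_0$-factor, on which $v$ is $H$-invariant. The map
$Y\to Z$ is equivariant for both $E_0$ and $H$, so it is $E$-equivariant.

Let $\iota:E\to K$ be an embedding. From now on we regard $E$ as a subgroup
of $\Gamma$ by means of $e\mapsto\rho(e)\iota(e)$. Thus $C\subset K$, and
$e\in E$ acts on $K$-invariant functions as $\rho(e)$. In particular $Z$,
which is generated by the $\Lambda$-translates of $P$, is an $E$-factor of
$X$. Let $\tilde X$ be given by Lemma \ref{ext}. On $\tilde X$ we have
\begin{equation}\label{ident}
\begin{gathered}
hv=v\ \ (h\in H),\qquad \kappa P=P\ \ (\kappa\in K),\\
v^2+(\theta^2v)^2=2,\qquad \langle v,\theta v\rangle=1/\sqrt2,\\
zv=-v,\qquad z^{b_i}v=(1-2\cdot1_{\{P=i\}})\,v\ \ (i\in I).
\end{gathered}
\end{equation}

Now let $(P_k,v_k)$ be as in the statement. Each identity in \eqref{ident}
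involves finitely many translates, so it holds for $(P_k,v_k)$ with an error
which tends to zero. Since $H$ is Kazhdan, there are real $H$-invariant unit
vectors $\xi_k\in L^2(X_k)$ with $\|\xi_k-v_k\|_2\to0$. Since $K$ is Kazhdan,
we can make $P_k$ invariant under $K$ by changing it on a set whose measure
tends to zero: choose the most probable letter given the $K$-invariant sets.
The last two lines of \eqref{ident} still hold asymptotically for
$(P_k,\xi_k)$, the quadratic identity in $L^1$ and the linear ones in $L^2$.

\emph{A spectral measure.} Let $M$ be the compact group of maps
$\chi:\mathcal B\to\mathbb Z/2$ which are additive on disjoint sets. It is
the dual of $\{z^b:b\in\mathcal B\}$, with $z^b$ corresponding to the function
$(-1)^{\chi(b)}$. The $\Lambda$-translates of $P_k$ are $K$-invariant, so
multiplication by functions of them commutes with $C$. Let $\sigma_k$ be the
joint spectral measure of $\xi_k$ for these multiplication operators and the
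$z^b$. It is a probability measure on $I^\Lambda\times M$. It is
$\Lambda$-invariant because the copy of $\Lambda$ in $S$ fixes $\xi_k$ and
acts on both families of operators in the natural way.

For a $K$-invariant indicator function $\phi$ we have
\[
\int\phi\,\xi_k^2=\tfrac12\int\phi\,\bigl(\xi_k^2+(\theta^2\xi_k)^2\bigr).
\]
Hence the total variation distance between the first marginal of $\sigma_k$
and the $\Lambda$-process of $P_k$ tends to zero.

Identify $Z$ with the closed set of point evaluations in $M$, and write
$M=\{0\}\cup Z\cup M_2$ as a disjoint union. If $\chi\ne0$ does not take the
value $1$ on two disjoint sets, then $\{b:\chi(b)=1\}$ is an ultrafilter and
$\chi\in Z$. So each $\chi\in M_2$ takes the value $1$ on two disjoint sets.
Let $s_k$ and $t_k$ be the masses which the second marginal of $\sigma_k$
gives to $\{0\}$ and to $M_2$. From $\|z\xi_k+\xi_k\|\to0$ we get $s_k\to0$.
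We claim that $t_k\to0$.

This is a form of the uncertainty principle for anticommuting involutions.
Suppose that $a_1,\dots,a_r\in\mathcal B$ are disjoint and that every $\chi$
in a Borel set $U\subset M$ equals $1$ on each of them. The spectral
projection $e_U$ commutes with $C$. Put $\xi=e_U\xi_k$ and $\eta=\theta\xi$.
Then $\xi$ is fixed by all $\alpha^b$, and $\eta$ is fixed by all $\beta^b$.
For $T\subset\{1,\dots,r\}$ let $a_T=\bigcup_{i\in T}a_i$. By \eqref{comm},
$\alpha^{a_i}$ multiplies $\beta^{a_T}\xi$ by $-1$ if $i\in T$, and by $1$
otherwise. So the $2^r$ vectors $\beta^{a_T}\xi$ are orthogonal. They all
have the same inner product with $\eta$, and Bessel's inequality gives
\[
|\langle e_U\xi_k,\theta\xi_k\rangle|=|\langle\xi,\eta\rangle|
\le2^{-r/2}\,\|e_U\xi_k\|^2 .
\]
Use this with $r=0$ for $\{0\}$, with $r=1$ and $a_1=Z$ for the point
evaluations, and with $r=2$ on the pieces of a countable Borel partition of
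$M_2$. Summing, we obtain
\[
\langle\xi_k,\theta\xi_k\rangle\le
s_k+\frac{1-s_k-t_k}{\sqrt2}+\frac{t_k}2 .
\]
The left side tends to $1/\sqrt2$, and the claim follows.

\emph{The joining.} Let $\sigma_k'$ be $\sigma_k$ conditioned on
$I^\Lambda\times Z$. It is invariant, and its total variation distance from
$\sigma_k$ tends to zero. By unique ergodicity, the $\Lambda$-process of $P$
under the second marginal of $\sigma'_k$ is exactly $\nu$. The last identity
in \eqref{ident} shows that
\[
\sigma_k\{(y,\chi):\chi(b_i)\ne1_{\{y(1)=i\}}\}\to0\qquad(i\in I).
\]
Hence $\sigma_k'\{(y,x):y(1)\ne P(x)\}\to0$. So the first marginals of
$\sigma_k'$ converge to $\nu$ in $\dbar$, and therefore so do the
$\Lambda$-processes of $P_k$.
\QED

\section{The Pinned Processes give a generic action}

Fix a countable group $G_0$ and an admissible group $D_0$, and let $N_0$ be
the trivial group. We define groups $G_n$, $D_n$, $L_n$, $N_n$ inductively.
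Alphabets will be of the form $I=\{1,\dots,p\}$. As soon as $G_j$ and $D_j$
are defined we fix a compatible metric on each $\Proc(G_j\times D_j,I)$. The
processes of a quotient of $G_j\times D_j$ form a closed subset of this
space.

Given $G_n$, $D_n$ and $N_n$, apply Lemma \ref{split} to $D_n$. Proposition
\ref{step} gives a quotient $W$ of $Q_0$ and a group
$G'\supset G_n\times W$. Proposition \ref{wreath} gives a quotient $W'$ of
$Q_1$ which contains $N_n$. For an integer $k\ge2$ put
\[
R=W'\times Q_2\times\dots\times Q_k,\quad L_{n+1}=W\times R,\quad
G_{n+1}=G'\times R,\quad D_{n+1}=Q_{k+1}.
\]
Whatever $k$ is, we have:
\begin{enumerate}
\item[(i)] $D_n$ maps onto $L_{n+1}\times D_{n+1}$, and
$N_n\subset L_{n+1}$.
\item[(ii)] $G_n\times L_{n+1}$ has infinite index in $G_{n+1}$, and
$gG_ng^{-1}\subset L_{n+1}$ for all $g\in G_{n+1}$ outside this subgroup.
\end{enumerate}
For $j\le n$ the group
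$\Gamma_{j,n+1}=G_j\times L_{j+1}\times\dots\times L_{n+1}$ is a quotient of
$G_j\times D_j$. As $k$ grows, its sets of processes form an increasing
sequence of closed subsets of a compact metric space. Such a sequence is
Cauchy in the Hausdorff metric. Replacing $k$ by $k+1$ replaces
$\Gamma_{j,n+1}$ by $\Gamma_{j,n+1}\times D_{n+1}$. So we can choose $k$ in
such a way that:
\begin{enumerate}
\item[(iii)] For $j\le n$ and $|I|\le n+1$, every process of
$\Gamma_{j,n+1}\times D_{n+1}$ is within $1/(n+1)$ of a process of
$\Gamma_{j,n+1}$.
\end{enumerate}

It remains to define $N_{n+1}$. By (i) and (ii), some conjugate $\Lambda_n$
of $L_{n+1}$ in $G_{n+1}$ contains $G_n$, and $\Lambda_n$ is Kazhdan. For
each $I$ choose a countable set $\mathcal D_n(I)$ which is weakly dense among
the ergodic members of $\Proc(G_n,I)$. Given $\nu\in\mathcal D_n(I)$, let
$L_{n+1}$ act trivially on $(I^{G_n},\nu)$ and co-induce from
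$G_n\times L_{n+1}$ to $G_{n+1}$. Let $\nu'$ be the $\Lambda_n$-process of the
original partition.

The process $\nu'$ is ergodic. Indeed, it depends only on the coordinates
$\lambda(G_n\times L_{n+1})$ with $\lambda\in\Lambda_n$. By (ii), the subgroup
$\lambda G_n\lambda^{-1}$ of $\Lambda_n$ acts ergodically on this coordinate
and trivially on all the others. So an invariant function depends on no finite
set of these coordinates, and it is constant. Let $N_{n+1}$ be the direct sum
of the groups $E(\Lambda_n,\nu')$ over all $I$ and all
$\nu\in\mathcal D_n(I)$. This completes the induction.

Let $K_n$ be the image of $D_n$ in $\prod_{m>n}L_m$. It is Kazhdan, and by (i)
we have $K_n=L_{n+1}\times K_{n+1}$. (Other Kazhdan groups with arbitrarily
long direct product decompositions are constructed in \cite{CDI}.) Define
\begin{equation}
\Gamma_n=G_n\times K_n\ \subset\ G_{n+1}\times K_{n+1}=\Gamma_{n+1},
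\qquad\Gamma=\bigcup_n\Gamma_n .
\end{equation}
The $G_n$ increase and the $K_n$ decrease.

\begin{prop}\label{tower}
\begin{enumerate}
\item[(a)] $\Gamma$ contains $G_0$ and is not finitely generated. In
particular it is not Kazhdan.
\item[(b)] If $g\in\Gamma\setminus\Gamma_n$ then $gG_ng^{-1}\subset K_n$.
\item[(c)] Every $\Gamma_j$-process is a weak limit of processes of
$\Gamma_j$-systems on each of which some $K_n$, $n\ge j$, acts trivially.
\end{enumerate}
\end{prop}

\pf (a) The $\Gamma_n$ increase strictly by (ii).

(b) Take $m\ge n$ with $g\in\Gamma_{m+1}\setminus\Gamma_m$. The
$G_{m+1}$-coordinate of $g$ is not in $G_m\times L_{m+1}$, and $K_{m+1}$
centralizes $G_m$. By (ii),
$gG_ng^{-1}\subset gG_mg^{-1}\subset L_{m+1}\subset K_n$.

(c) The group $\Gamma_j=\Gamma_{j,n+1}\times K_{n+1}$ is a quotient of
$\Gamma_{j,n+1}\times D_{n+1}$. Apply (iii).
\QED

For $\nu\in\Proc(G_n,I)$, let $K_n$ act trivially on $(I^{G_n},\nu)$ and
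co-induce from $\Gamma_n$ to $\Gamma$. Write $\nu^\Gamma$ for the
$\Gamma$-process of the original partition. In general a process has many
extensions to a larger group. Part (b) above leaves just one.

\begin{lem}\label{indep}
Let $P$ be a $K_n$-invariant partition of a $\Gamma$-system, and suppose that
its $G_n$-process $\nu$ is ergodic. Then its $\Gamma$-process is $\nu^\Gamma$.
\end{lem}

\pf The $\sigma$-algebra $\mathcal W$ generated by the $G_n$-translates of $P$
is $\Gamma_n$-invariant, and $K_n$ acts trivially on it. We must show that the
algebras $g\mathcal W$, for $g\Gamma_n\in\Gamma/\Gamma_n$, are independent. By
Proposition \ref{tower}(b), $G_n$ acts trivially on $g\mathcal W$ when
$g\notin\Gamma_n$. Let $f$ and $h$ be bounded functions, with $f$ measurable
for $\mathcal W$ and $h$ measurable for the join of the other algebras. Then
$\int fh=\int(\gamma f)h$ for $\gamma\in G_n$. By ergodicity the constant
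$\int f$ lies in the closed convex hull in $L^2$ of the $\gamma f$. Hence
$\int fh=\int f\int h$. Translating, we see that each of the algebras is
independent of the join of the others.
\QED

\begin{df}
A process $\tau\in\Proc(\Gamma,I)$ is \emph{pinned} if it is the first marginal
of a process $\tilde\tau\in\Proc(\Gamma,I\times J)$, for some finite $J$, such
that whenever $\tilde\tau_k\to\tilde\tau$ weakly, the first marginals of
$\tilde\tau_k$ converge to $\tau$ in $\dbar$.
\end{df}

\begin{prop}\label{dense}
The processes $\nu^\Gamma$ with $\nu\in\bigcup_n\mathcal D_n(I)$ are pinned,
and they are weakly dense in $\Proc(\Gamma,I)$.
\end{prop}

\pf Let $\nu\in\mathcal D_n(I)$ and let $P$ be the partition of the co-induced
system $X$ whose process is $\nu^\Gamma$. It is $K_n$-invariant. Since
$\Gamma_{n+1}/\Gamma_n=G_{n+1}/(G_n\times L_{n+1})$, its $\Lambda_n$-process is
$\nu'$. The group $\Gamma$ contains $\Lambda_n\times K_{n+1}$, and
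\[
E(\Lambda_n,\nu')\subset N_{n+1}\subset L_{n+2}\subset K_{n+1}.
\]
So the Pinning Lemma applies. Let $\tilde\tau$ be the $\Gamma$-process of the
resulting pair $(P,v)$.

Suppose that the processes of $(P_k,v_k)$, on systems $X_k$, converge weakly to
$\tilde\tau$. As $G_n\subset\Lambda_n$, the $G_n$-processes of $P_k$ converge to
$\nu$ in $\dbar$. As $K_n$ is Kazhdan and fixes $P$, we may assume that $P_k$ is
$K_n$-invariant, after changing it on a set whose measure tends to zero. Choose
joinings $Y_k$ of the $G_n$-process of $P_k$ with $\nu$ in which the probability
of disagreement tends to zero. Regard $Y_k$ as a $\Gamma_n$-system on which
$K_n$ acts trivially. Its first coordinate is a $\Gamma_n$-factor of $X_k$.

By Lemma \ref{ext}, some extension of $X_k$ has $Y_k$ as a $\Gamma_n$-factor,
compatibly with $P_k$. On this extension the second coordinate of $Y_k$ gives a
$K_n$-invariant partition $P_k'$ whose $G_n$-process is exactly $\nu$, and
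$\Pr(P_k\ne P_k')\to0$. By Lemma \ref{indep} the $\Gamma$-process of $P_k'$ is
$\nu^\Gamma$. Thus $\nu^\Gamma$ is pinned.

For density, it suffices to approximate the restriction of a given
$\Gamma$-process to $\Gamma_j$, for each $j$. By Proposition \ref{tower}(c) we
can assume that this restriction comes from a $\Gamma_j$-system on which $K_n$
acts trivially, where $n\ge j$. This is a system for $\Gamma_j/K_{n+1}$, which
is a subgroup of $G_n\times L_{n+1}$ and so has infinite index in $G_{n+1}$.
Co-induction to $G_{n+1}$ yields an ergodic process with the given restriction.
Approximate it weakly by $\nu\in\mathcal D_{n+1}(I)$. Then $\nu^\Gamma$ is as
close as we wish to the given process on $\Gamma_j$.
\QED

We pass from processes to actions by means of Rosendal's criterion
\cite[Proposition 3.2]{BMT}. It applies because there is a dense class
\cite{GTW}. A comeager orbit of a Polish group is a $G_\delta$ set by Effros's
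theorem. The next two statements hold for any countable group.

\begin{theo}\label{crit}
A countable group $\Gamma$ has a generic action iff the following holds. For
every neighborhood $V$ of the identity in $\Aut(\mu)$, every nonempty open
$U\subset\Act(\Gamma)$ contains a nonempty open $U'$ such that
$V\cdot W_1\cap W_2\ne\emptyset$ for all nonempty open $W_1,W_2\subset U'$.
\end{theo}

\begin{lem}\label{transfer}
Let $U$ be a neighborhood of $a\in\Act(\Gamma)$, let $R$ be a partition of $X_0$
and let $\epsilon>0$. There are a partition $P$ refining $R$ and a weak
neighborhood $\mathcal N$ of its process under $a$ with the following property.
If $P'$ is a partition of an atomless system $Y$ whose process lies in
$\mathcal N$, then some measure space isomorphism $\phi:Y\to X_0$ carries the
action on $Y$ into $U$ and satisfies $\Pr(P\circ\phi\ne P')<\epsilon$.
\end{lem}

\pf Choose $P$ refining $R$, a finite set $F\ni1$ and $\delta<\epsilon$ so that
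$U$ contains every $b$ with $\mu(b(\gamma)P\ne a(\gamma)P)<2\delta$ for all
$\gamma\in F$. Let $\mathcal N$ consist of the processes whose marginal on $I^F$
is at total variation distance less than $\delta$ from that of $(a,P)$. As both
spaces are atomless, some $\phi$ matches the tuples $(\gamma P')_{\gamma\in F}$
and $(a(\gamma)P)_{\gamma\in F}$ off a set of measure less than $\delta$. This
$\phi$ is as required.
\QED

\begin{theo}\label{main}
Every countable group $G_0$ embeds in a countable group $\Gamma$ without
property (T) for which one conjugacy class is a dense $G_\delta$ subset of
$\Act(\Gamma)$. The actions in this class are free and weakly mixing.
\end{theo}

\pf Let $\Gamma$ be the group constructed above. We verify the condition of
Theorem \ref{crit}. Given $V$, choose a partition $R$ and $\epsilon>0$ so that
$V$ contains every $T$ with $\mu(R\circ T\ne R)<6\epsilon$. Given $U$, pick
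$a\in U$ and take $P$ and $\mathcal N$ from Lemma \ref{transfer}. By Proposition
\ref{dense}, $\mathcal N$ contains a pinned process $\tau$. Realize
$\tilde\tau$ on an atomless system and transport it to $X_0$. We get an action
$b\in U$ and partitions $P',P''$ of $X_0$, with joint process $\tilde\tau$ under
$b$, such that $\mu(P\ne P')<\epsilon$.

The process of $(P',P'')$ is a weakly continuous function of the action. So $b$
has an open neighborhood $U'\subset U$ on which the process of $P'$ stays at
$\dbar$ distance less than $\epsilon$ from $\tau$. For any two actions in $U'$
the processes of $P$, and hence those of $R$, are at distance less than
$4\epsilon$.

Let $W_1,W_2\subset U'$ be open and let $c_i\in W_i$. A joining of factors lifts
to a joining of the systems. Hence $c_1$ and $c_2$ have a joining $Y$, with
projections $\pi_1$ and $\pi_2$, such that
$\Pr(R\circ\pi_1\ne R\circ\pi_2)<4\epsilon$. Apply Lemma \ref{transfer} to $c_i$,
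$W_i$, $R$ and $\epsilon$, and pull the resulting partition back to $Y$ by
$\pi_i$. This gives isomorphisms $\phi_i:Y\to X_0$ which carry the action on $Y$
into $W_i$ and satisfy $\Pr(R\circ\phi_i\ne R\circ\pi_i)<\epsilon$. Then
$T=\phi_2\phi_1^{-1}$ belongs to $V$ and conjugates a member of $W_1$ to a member
of $W_2$.

So $\Gamma$ has a generic action. The free actions of any countable group are
residual \cite[Section 10]{K}. Since $\Gamma$ is not Kazhdan, so are the weakly
mixing ones \cite{KP}.
\QED

In particular, the generic class is also comeager in the space of ergodic
actions of $\Gamma$. Conjugation on that space is therefore not turbulent on any
invariant dense $G_\delta$ set.

\section{A Kazhdan Group with no Generic Action}

In this section we show that property (T) does not produce a generic action
either. The obstruction is recursion theoretic. Arguments of this kind were used
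for Cantor actions by Hochman \cite{H} and by Carrasco-Vargas \cite{CV}, and the
device of inseparable relations is due to Miller \cite{Mi}.

\begin{theo}
There is a finitely presented Kazhdan group $\Lambda$ such that every conjugacy
class in $\Act(\Gamma)$ is meager whenever $\Gamma$ is a finitely generated,
recursively presented group containing $\Lambda$. This applies in particular to
$\Gamma=\Lambda$.
\end{theo}

\pf Let $S_0,S_1\subset\mathbb N$ be disjoint recursively enumerable sets which no
recursive set separates. Consider the elementary abelian $2$-group with generators
$z,g_1,g_2,\dots$ and relations $g_n=1$ for $n\in S_0$ and $g_n=z$ for $n\in S_1$.
In this group $z\ne1$. By the embedding theorems of Higman--Neumann--Neumann and of
Higman, it lies in a finitely presented group $M$ in which the $g_n$ are given by a
computable sequence of words.

Let $D$ be admissible. The group $M*D$ is hyperbolic relative to $M$, and $D$ is a
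suitable subgroup in the sense of \cite{Os}. By \cite[Theorem 2.4]{Os}, $M*D$ has a
quotient $\Lambda$ in which $M$ embeds, onto which $D$ maps, and which is hyperbolic
relative to $M$. So $\Lambda$ is Kazhdan and finitely presented.

Suppose that $\Gamma\supset\Lambda$ is as in the statement and has a generic action.
Fix $A\subset X_0$ of measure $1/2$ and put
$f_\gamma(a)=\mu(a(\gamma)A\,\triangle\,A)$. Apply Theorem \ref{crit} with
\[
V=\{T:\mu(TA\,\triangle\,A)<1/10\},\qquad U=\{a:f_z(a)>9/10\}.
\]
The set $U$ is nonempty, because in a free action the involution $z$ maps some set
onto its complement. Conjugation by a member of $V$ changes $f_\gamma$ by less than
$1/5$. So each of the continuous functions $f_\gamma$ oscillates by at most $1/5$ on
$U'$.

Now apply Lemma \ref{transfer} to a point of $U'$, with $R=1_A$ and
$\epsilon=1/100$. We obtain an alphabet $I$, a map $\pi:I\to\{0,1\}$ and a nonempty
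weakly open set $\mathcal N\subset\Proc(\Gamma,I)$. On $\mathcal N$ each function
\[
f_\gamma(\nu)=\nu\{y:\pi(y(\gamma))\ne\pi(y(1))\}
\]
oscillates by less than $1/2$, and $f_z>3/4$. Choose a nonempty set
$\mathcal N_0\subset\mathcal N$ defined by finitely many non-strict rational
inequalities on the measures of cylinder sets. For every $\gamma$ at least one of the
following holds:
\begin{enumerate}
\item[(1)] $f_\gamma<3/4$ throughout $\mathcal N_0$.
\item[(2)] $f_\gamma>0$ throughout $\mathcal N_0$.
\end{enumerate}
Statement (1) is false for $\gamma=z$, and statement (2) is false for $\gamma=1$.

When either statement is true, this can be verified by a finite computation from a
word for $\gamma$. To see this, regard $\Gamma$-processes as processes of the free
group on the generators of $\Gamma$ for which $y(r)=y(1)$ almost surely, for every
relation $r$. The members of $\mathcal N_0$ which violate the statement are then the
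solutions in $[0,1]$ of a recursively enumerable system of non-strict rational linear
inequalities, whose unknowns are the measures of the cylinder sets. By compactness,
there is no solution iff some finite subsystem has none, and the latter is decidable.

Given $n$, run the two searches for $\gamma=g_n$ in parallel. One of them ends. For
$n\in S_0$ it is the search for (1), and for $n\in S_1$ it is the search for (2). This
separates $S_0$ from $S_1$ recursively, a contradiction.
\QED

The group of Theorem \ref{main} fails to have property (T) because it is a strictly
increasing union, and this union is also what allows every process to be approximated
by a co-induced one. Our method does not settle the following.

\begin{prob}
Is there a finitely generated group without property (T) which has a generic action?
Can such a group map onto $\mathbb Z$?
\end{prob}

\end{document}
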